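\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,enumitem}
\usepackage{hyperref}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A sharp threshold for sum-product bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to a set $A\subset\N_0$ a dimension, which measures how little it concentrates on arithmetic progressions. If $0,1\in A$ and $\dim A>1/k$, then every nonnegative integer is a sum of boundedly many products of $k$ elements of $A$. This can fail when $\dim A=1/k$. We deduce a characterization of sum-product bases, and we show that a multiplicative set is an additive basis if and only if its counting function grows at least like a power.
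\end{abstract}
\maketitle

\section{\bf Introduction}

By Schnirelmann's theorem, a set of positive lower density containing $0$ and $1$ is an additive basis. Sparse sets, such as the $k$-th powers, are usually treated one at a time, through their own arithmetic. The sum-product phenomenon suggests that a general theorem should hold for sparse sets too, once products are allowed.

Hennecart, Prakash and Pramod \cite{HPP} call $A$ an \emph{$f$-sum-product basis} for $\N_0$ if $f(A,\dots,A)=\N_0$, where $f$ is a polynomial. They construct thin examples, for instance one for $xy+zt$ with $O(\sqrt X/\log^{1/4}X)$ elements up to $X$. They also recall the \emph{covering} problem, which asks what size forces a given set to be such a basis. In this paper we solve the covering problem in $\N_0$ for sums of boundedly many products of $k$ factors.

\medskip\noindent
\textbf{Notation}. We write $\N_0=\N\cup\{0\}$ and $A(X)=|A\cap[1,X]|$. The product set of $A$ and $B$ is $AB$, the $k$-fold product set is $A^k$, the $h$-fold sumset is $hA$, and $v\cdot A$ is a dilate. Progressions are finite arithmetic progressions of integers, possibly with one term. We put $e(x)=\exp(2\pi ix)$. The uniform probability measure on $E$ is $u_E$, and $\mu^\circ$ is the law of $x-x'$ for independent $x,x'$ of law $\mu$.

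\medskip
The counting function is not the right notion of size here, as Theorem~\ref{sharp} will show. Call a probability measure $\mu$ on $\Z\cap[0,X]$ \emph{$(\sigma,C)$-spread at scale $X$} if
$$
\mu(P)\le C\left(\frac{|P|}{X}\right)^{\sigma}\quad\text{for every progression }P.
$$
Let $\dim A$ be the supremum of the $\sigma\ge0$ such that, for some $C$ and all large $X$, the set $A\cap[0,X]$ carries such a measure. This imitates Frostman's description of Hausdorff dimension, with progressions in place of intervals. We have $\dim A\le1$, with equality for sets of positive lower density. Our main result, proved in Sections~\ref{basic}--\ref{global}, is the following.

\begin{thm}\label{main}
Let $A_1,\dots,A_k\subset\N_0$ contain $0$ and $1$, and suppose that
$$\dim A_1+\dots+\dim A_k>1.$$
Then $h(A_1\cdots A_k)=\N_0$ for some $h$. In particular, if $0,1\in A$ and $\dim A>1/k$, then $hA^k=\N_0$ for some $h$.
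\end{thm}

In Section~\ref{example} we show that the threshold is exact.

\begin{thm}\label{sharp}
\begin{enumerate}[label={\rm(\alph*)}]
\item For every $k\ge2$ there is a set $A\ni0,1$ with $\dim A=1/k$ such that $hA^k$ has density zero for all $h$.
\item There is a set $A\ni0,1$ such that $hA^k$ has density zero for all $h$ and $k$.
\end{enumerate}
In both cases one can have $A(X)\gg X/\log X$.
\end{thm}

\begin{cor}
A set $A\subset\N_0$ containing $0$ and $1$ is an $f$-sum-product basis for some polynomial $f$ with coefficients in $\N_0$ if and only if $\dim(hA^k)>0$ for some $h$ and $k$.
\end{cor}

Indeed $f(A,\dots,A)$ lies in some $hA^k$, which gives the necessity. For the sufficiency, apply Theorem~\ref{main} to $hA^k$ and use $(hA^k)^l\subset h^lA^{kl}$.

Section~\ref{multi} contains an application to ordinary additive bases. A set $S\subset\N$ is \emph{multiplicative} if its indicator function is multiplicative.

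\begin{thm}\label{mult}
Let $S$ be a multiplicative set. Then $S\cup\{0\}$ is an additive basis of finite order if and only if there is $\delta>0$ such that $S(X)\ge X^\delta$ for all large $X$.
\end{thm}

When $S$ is the set of $k$-th powers, this is the Hilbert--Waring theorem, which thus depends only on multiplicativity and growth. One may equally take the $k$-th powers of the squarefree integers composed of primes from any set $\mathcal P$ with $\mathcal P(X)\gg X^{c}$, $c>0$. Nothing has to be known about the distribution of $\mathcal P$.

\medskip
The closest earlier results concern fields. Glibichuk and Konyagin \cite{GK} proved that $hA^k=\mathbb F_p$, with $h=h(k,\eps)$, when $|A|>p^{1/k+\eps}$, and Bourgain \cite{B09} proved the corresponding exponential sum bound. Orponen, de Saxc\'e and Shmerkin \cite{OSS} obtained the real analogue of this bound, which we shall use. They deduced that $A_1\cdots A_k$ generates $(\R,+)$ if the $A_i$ are Borel sets whose Hausdorff dimensions have sum greater than $1$. For an arbitrary modulus, Bourgain \cite{B08} has a multilinear bound in which the number of factors must be sufficiently large. Theorem~\ref{mult} may be compared with the description of the automatic sets that are bases, due to Bell, Hare and Shallit \cite{BHS}.

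These results on fields and residue rings do not by themselves cover the integers. A product of $k$ factors of size $X$ has size $X^k$, and they describe it only modulo $q\le X$ or with relative precision $1/X$. We therefore write a large integer as a sum of three elements of $h(A_1\cdots A_k)$. The first gives the approximate size. The second fixes the class modulo an integer $d$. The third runs through a progression of difference $d$, whose length is a large power of a bound for $d$. We have no control on the factorization of $d$, so we also need the sharp form of Bourgain's bound for every modulus. We prove it in Section~\ref{local}, starting from the idea of Edgar and Miller \cite{EM} of exploiting the kernel of a generic linear form.

\section{\bf Some basic results on approximate groups}\label{basic}

In this section and the next, $q$ runs through a sequence tending to infinity and $G=\Z/q\Z$. Sets and measures depend on $q$, while exponents and numbers of variables are fixed. We write $x\la y$ for $x\le q^{o(1)}y$, uniformly in the elements, divisors and subgroups involved. The number of divisors of $q$ is $\la1$. We put $\widehat\mu(\xi)=\sum_x\mu(x)e(\xi x/q)$ and
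$$
b(\mu_1,\dots,\mu_k)=\big|\E\, e(x_1\cdots x_k/q)\big|,
$$
where the $x_i$ are independent with laws $\mu_i$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
b(\mu^\circ,\eta)\ge b(\mu,\eta)^2.
\end{equation}

Write $E\prec V$ if $E$ is covered by $\la1$ translates of $V$. An \emph{approximate group} is a set $V=-V\ni0$ with $2V\prec V$. A subset $E$ of $V$ is \emph{dense} if $|E|\ga|V|$. A probability measure $\mu$ is \emph{flat on $V$} if it is supported on $V$ and $\max\mu\la1/|V|$. It is \emph{$\sigma$-diffuse} if $\mu(a+r\cdot G)\la r^{-\sigma}$ for all $a\in G$ and $r\mid q$. We shall use three facts about approximate groups $V,V'$.

\begin{enumerate}[label=(F\arabic*)]
\item If $E$ is dense in $V$, then $V\prec E-E$. This is Ruzsa's covering lemma.
\item If $\varphi$ is a homomorphism, each of its fibres meets $V$ in at most $|2V|/|\varphi(V)|$ points. Applied to addition on $V\times V'$, this shows that the convolution of measures flat on $V$ and $V'$ is flat on $V+V'$. Applied to reduction modulo $r$, it shows that if $\mu$ is $\sigma$-diffuse and $\mu(V+t)\ga1$, then $u_V$ is $\sigma$-diffuse, and so is $u_E$ for dense $E\subset V$.
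\item Given boundedly many dense subsets of $V$, there is a dense $E\subset V$ of which each contains a translate. This follows by induction from $\sum_{t\in2V}|E\cap(E'-t)|=|E||E'|$.
\end{enumerate}

For the covering lemma, Pl\"unnecke's inequality and the Balog--Szemer\'edi--Gowers theorem, see \cite{TV}. The iteration in the next proof is the one behind the asymmetric form of the last theorem \cite[\S2.6]{TV}; compare also \cite{BLZ}.

\begin{lemma}\label{structure}
If $b(\mu,\eta)\ga1$, there are an approximate group $V$, an element $t$ and a measure $\nu$ flat on $V$ such that $\mu(V+t)\ga1$ and $b(\nu,\eta)\ga1$.
\end{lemma}

\begin{proof}
Let $\alpha=b(\mu,\eta)$. For a suitable $\zeta$ of modulus $1$, the set where $\operatorname{Re}\zeta\widehat\eta\ge\alpha/2$ and $\mu\ge\alpha/(4q)$ has $\mu$-measure at least $\alpha/4$. Splitting it dyadically according to the value of $\mu$, we find a set $E_0$ such that $u_{E_0}\la\mu$ pointwise and $b(u_E,\eta)\ge\alpha/2$ for all nonempty $E\subset E_0$. By \eqref{cs} we may repeat this with $u_{E_0}^\circ$ in place of $\mu$, and so on. We obtain sets $E_0,\dots,E_J$ with
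$$
u_{E_{j+1}}\la u_{E_j}^\circ,\qquad b(u_E,\eta)\ga1\quad(\emptyset\ne E\subset E_j).
$$
For each fixed $J$ the product of all the implied factors is $q^{o(1)}$. This remains so if $J$ tends to infinity slowly enough.

Some $j<J$ has $|E_{j+1}|\le q^{1/J}|E_j|$. Then $\|u_{E_j}^\circ\|_2^2\ga1/|E_j|$, so $E_j$ has additive energy $\ga|E_j|^3$. The Balog--Szemer\'edi--Gowers theorem gives $E\subset E_j$ with $|E|\ga|E_j|$ and $|E-E|\la|E|$. By Pl\"unnecke's inequality and the covering lemma, $V=E-E$ is an approximate group. The measure $\nu=u_E^\circ$ is flat on $V$, and $b(\nu,\eta)\ga1$ by \eqref{cs}.

Finally, $\max_tu_{E_j}(V+t)\ga1$, and the operation $\circ$ does not increase the largest measure of a translate of $V$. Going back through $E_{j-1},\dots,E_0$, we get $\max_t\mu(V+t)\ga1$.
\end{proof}

\begin{lemma}\label{chain}
Let $\nu_0,\dots,\nu_l$ be flat on approximate groups $V_0,\dots,V_l$, and suppose that $b(\nu_0,\dots,\nu_l,\eta)\ga1$. Then there are dense sets $E_j\subset V_j$ $(1\le j\le l)$, an approximate group $T$ and a measure $\alpha$ flat on $T$ such that $b(\alpha,\eta)\ga1$ and
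$$(v_1\cdots v_l)\cdot V_0\prec T\quad\text{for all }v_j\in E_j.$$
\end{lemma}

\begin{proof}
For $l=0$ take $T=V_0$ and $\alpha=\nu_0$. Otherwise let $x_j$ have law $\nu_j$ and $y$ have law $\eta$, and apply Lemma~\ref{structure} to the laws of $x_0x_1$ and $x_2\cdots x_ly$. We get an approximate group $T'$ and a measure $\nu'$ flat on $T'$ with
$$\PP(x_0x_1\in T'+t)\ga1,\qquad b(\nu',\nu_2,\dots,\nu_l,\eta)\ga1.$$
For each $v$ in a dense set $E_1\subset V_1$, there is then a dense $E\subset V_0$ with $v\cdot E\subset T'+t$. By (F1), $v\cdot V_0\prec T'$. Now apply the induction hypothesis to $T',V_2,\dots,V_l$.
\end{proof}

\begin{lemma}\label{dual}
Let $\nu,\alpha_1,\dots,\alpha_m$ be flat on approximate groups $V,T_1,\dots,T_m$. Suppose that $u_V$ is $\sigma$-diffuse and that $b(\alpha_i,\nu)\ga1$ for all $i$. Then $U=T_1+\dots+T_m$ satisfies $|2U\cap H|\la|H|^{1-\sigma}$ for every subgroup $H$ of $G$.
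\end{lemma}

\begin{proof}
Each $|\widehat\alpha_i|$ is $\ga1$ on a dense subset of $V$. By (F3) there are a dense $Z\subset V$ and elements $t_i$ with $|\widehat\alpha_i(z+t_i)|\ga1$ for $z\in Z$. Let $\gamma$ be the convolution of the functions $\alpha_i(x)e(t_ix/q)$. It is supported on $U$, we have $|\gamma|\la1/|U|$ by (F2), and $|\widehat\gamma|\ga1$ on $Z$.

Put $r=|H|$, and let $\gamma_1,\dots,\gamma_N$ be the restrictions of $\gamma$ to the cosets of $H$ meeting $U$. Then $|\widehat\gamma_j(z)|$ depends only on $z$ modulo $r$, and $Z$ meets $\ga r^\sigma$ classes modulo $r$. By Cauchy--Schwarz and Parseval,
$$
r^\sigma\la N\sum_{j\le N}\ \sum_{z\bmod r}|\widehat\gamma_j(z)|^2=Nr\|\gamma\|_2^2\la\frac{Nr}{|U|}.
$$
Since $N|2U\cap H|\le|3U|\la|U|$, the lemma follows.
\end{proof}

The last lemma turns Fourier decay into exact covering, at a small cost in the modulus.

\begin{lemma}\label{cover}
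Fix $c>0$ and $0<\eps<1$. Let $\eta$ be a probability measure on $G$, with support $S$, such that $0\le\widehat\eta(\xi)\la\ord(\xi)^{-c}$. Then there are a fixed $m$ and divisors $Q\le q^\eps$ and $q'\ga q$ of $q$ such that the image of $mS$ in $\Z/q'\Z$ contains all multiples of $Q$.
\end{lemma}

\begin{proof}
Write $q=\prod p^{n_p}$, and put $Q=\prod p^{\lfloor\eps n_p\rfloor}$ and $H=Q\cdot G$. For a character $\chi$ of $H$, let $w(\chi)$ be the product of the $p^{n_p}$ over the primes $p$ dividing its order. If $\chi$ is the restriction of $x\mapsto e(\xi x/q)$, then each such $p$ divides $\ord(\xi)$ to a power greater than $\eps n_p$. Hence $w(\chi)\le\ord(\xi)^{1/\eps}$.

Take $m\ge(3+5/\eps)/c$, and let $F(\chi)$ be the sum of $\widehat\eta(\xi)^m$ over the $\xi$ restricting to $\chi$. As $\sum_\xi\ord(\xi)^{-3}<2$, we have $F(\chi)\la w(\chi)^{-5}$. Also $F\ge1$ at the trivial character. If $\chi_0$ maximizes $F(\chi)w(\chi)^4$, it follows that $w(\chi_0)\la1$.

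Put $q'=q/w(\chi_0)$, which is coprime to $w(\chi_0)$. Write $H=H_0\oplus H'$, where $|H_0|$ divides $w(\chi_0)$ and $|H'|$ divides $q'$. For $x\in H'$, Fourier inversion gives
$$
\frac q{|H_0|}\sum_{y\in H_0}\eta^{*m}(x+y)\chi_0(y)=\sum_{\chi\text{ trivial on }H_0}F(\chi_0\chi)\overline{\chi(x)}.
$$
On the right, $w(\chi_0\chi)=w(\chi_0)w(\chi)$, so $F(\chi_0\chi)\le F(\chi_0)w(\chi)^{-4}$. At most $w$ characters have $w(\chi)=w$, and $\sum_{w\ge2}w^{-3}<1$. The right side is therefore nonzero. Thus $x+y\in mS$ for some $y\in H_0$, and $y\equiv0\pmod{q'}$.
\end{proof}

\section{\bf Sum-product estimates modulo $q$}\label{local}

In this section we prove the following result.

\begin{prop}\label{modq}
Let $\sigma_1,\dots,\sigma_k\in(0,1]$ have sum greater than $1$, and let $C\ge1$. There is $\tau>0$ such that $b(\mu_1,\dots,\mu_k)\le q^{-\tau}$ whenever $q$ is large and $\mu_i(a+r\cdot G)\le Cr^{-\sigma_i}$ for all $i$, $a$ and $r\mid q$.
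\end{prop}

We need the linearity test of Blum, Luby and Rubinfeld \cite{BLR}: \emph{if a map $f$ between finite abelian groups satisfies $f(t+u)=f(t)+f(u)$ for at least $9/10$ of the pairs $(t,u)$, then it agrees with a homomorphism on at least $4/5$ of its domain.}

\begin{lemma}\label{relations}
Fix $\sigma,c>0$ and $0<\eps<1$. Let $\mathbf E=E_1\times\dots\times E_k\subset G^k$, with each $u_{E_i}$ $\sigma$-diffuse. Let $\lambda(x)=\sum\lambda_ix_i$ be a linear form such that
$$\prod_i|\widehat u_{E_i}(\lambda_i\xi)|^2\la\ord(\xi)^{-c}.$$
Then there are a fixed $m$, a divisor $q'\ga q$ of $q$, and a set $\mathcal R\subset m(\mathbf E-\mathbf E)$ of at most $k/\eps$ solutions of $\lambda(\rho)\equiv0\pmod{q'}$, which generates a subgroup $L$ of $(\Z/q'\Z)^k$ with
$$|L|\ga q^{k-1-C_1\eps},\qquad C_1=13k+1/\sigma.$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{cover} to the image of $u_{\mathbf E}^\circ$ under $\lambda$, obtaining $m_0$, $Q$ and $q'$. Put $\mathbf S=m_0(\mathbf E-\mathbf E)$, $G'=\Z/q'\Z$ and $H=Q\cdot G'$. For each $t\in H$ choose $x(t)\in\mathbf S$ with $\lambda(x(t))\equiv t\pmod{q'}$.

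Call $\rho\in3\mathbf S$ a \emph{relation} if $\lambda(\rho)\equiv0\pmod{q'}$. Starting from $\mathcal R=\emptyset$, adjoin a relation to $\mathcal R$ as long as one has order greater than $q^\eps$ modulo the subgroup $L$ of $G'^k$ generated so far. This stops after at most $k/\eps$ steps. Every relation then has order at most $q^\eps$ in $M=G'^k/L$. In particular, if $\Phi(t)$ is the image of $x(t)$ in $M$, this holds for
$$\Delta(t,u)=\Phi(t+u)-\Phi(t)-\Phi(u).$$

A subscript $p$ will denote the $p$-primary component in $M$. Let $j(p)\ge0$ be least such that $p^{j(p)}\Delta_p(t,u)=0$ for at least $9/10$ of the pairs. Then $p^{j(p)}$ divides $\ord\Delta(t,u)$ for at least $1/10$ of them. Averaging $\log\ord\Delta$, we get $D:=\prod p^{j(p)}\le q^{10\eps}$. By the linearity test, there is a homomorphism $\Psi:H\to M$ such that, for each $p$, $D\Phi_p=\Psi_p$ on at least $4/5$ of $H$. Fix $t\in H$. For each $p$, at least $3/5$ of the $u\in H$ then satisfy
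$$\Psi_p(t)-D\Phi_p(t)=D\Delta_p(t,u).$$
Averaging $\log\ord\Delta(t,u)$ over $u$, we see that $\Psi(t)-D\Phi(t)$ has order at most $q^{2\eps}$.

Choose $x^*\in\mathbf E$ so that $t=\lambda(x-x^*)\bmod q'$ lies in $H$ for a proportion at least $1/Q$ of the $x\in\mathbf E$. For such $x$, the vector $x-x^*-x(t)$ is a relation. So the order $s$ of $D(x-x^*)-\Psi(t)$ in $M$ is at most $q^{3\eps}$. Since $s\mid q$, one value of $s$ occurs for a proportion $\ga q^{-\eps}$ of the $x\in\mathbf E$. Modulo $q'$, these $x$ lie in one coset of the group
$$L'=\{y\in G'^k:\ sDy+L\in\Psi(H)\},\qquad |L'|\le(sD)^kq|L|.$$
In a coset of $L'$, the coordinates $x_1,\dots,x_{i-1}$ determine $x_i$ modulo a divisor $r_i$ of $q'$, where $r_1\cdots r_k=[G'^k:L']$. Hence $q^{-\eps}\la[G'^k:L']^{-\sigma}$. This gives $|L'|\ga q^{k-\eps/\sigma}$, and the bound for $|L|$ follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{modq}]
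If the proposition is false, then along some sequence of moduli there are $\sigma_i$-diffuse measures $\mu_i$ with $b(\mu_1,\dots,\mu_k)\ga1$. Put $\kappa=\sum\sigma_i-1>0$.

\medskip\noindent
\emph{Structure.} Apply Lemma~\ref{structure} to each variable in turn, with $\eta$ the law of the product of the others. We obtain measures $\nu_i$, flat on approximate groups $V_i$, with $b(\nu_1,\dots,\nu_k)\ga1$. By (F2), $u_{V_i}$ is $\sigma_i$-diffuse.

For $i\ne l$, apply Lemma~\ref{chain} with $V_i$ as the first group and $\eta=\nu_l$. It gives an approximate group $T_{il}$ and dense sets $E_j^{il}\subset V_j$ for $j\ne i,l$. Put $U_l=\sum_{i\ne l}T_{il}$. By (F3) there are dense sets $E_j\subset V_j$ with $E_j-E_j\subset E_j^{il}-E_j^{il}$ whenever $i,j,l$ are distinct. Expanding the product, we get for every fixed $m$
\begin{equation}\label{mono}
\Big(\prod_{j\ne i,l}v_j\Big)\cdot(E_i-E_i)\prec U_l\qquad\big(i\ne l,\ v_j\in m(E_j-E_j)\big).
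\end{equation}
Write $\mathbf E=E_1\times\dots\times E_k$ and $\mathbf U=U_1\times\dots\times U_k$.

\medskip\noindent
\emph{A generic linear form.} Let $f_i=|\widehat u_{E_i}|^2+1_{2U_i}$. By Parseval and Lemma~\ref{dual}, the sum of $f_i$ over the subgroup of order $r$ is $\la r^{1-\sigma_i}$. Let $\lambda_k=1$, and choose $\lambda_1,\dots,\lambda_{k-1}\in G$ uniformly and independently. If $\xi$ has order $r$ and $i<k$, then $\lambda_i\xi$ is uniform on that subgroup. Hence
$$\E\sum_{\ord\xi=r}\prod_if_i(\lambda_i\xi)\la r^{-\kappa}.$$
Summing over $r\mid q$, we can fix $\lambda=(\lambda_1,\dots,\lambda_k)$ with $\sum_\xi\ord(\xi)^\kappa\prod_if_i(\lambda_i\xi)\la1$. In particular,
\begin{equation}\label{line}
|\{\xi\in G:\ \xi\lambda\in2\mathbf U\}|\la1,
\end{equation}
and Lemma~\ref{relations} applies with $c=\kappa$, $\sigma=\min\sigma_i$ and any fixed $\eps$. Let $q'$, $\mathcal R$ and $L$ be as given there. The set
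$$\mathbf K=\{x\in\mathbf E-\mathbf E:\ \lambda(x)=0\}$$
has at least $|\mathbf E|/q\ga q^\kappa$ elements. We shall show that it is much smaller.

\medskip\noindent
\emph{Determinants.} Let $\rho_1,\dots,\rho_{k-2}\in\mathcal R$ and let $\mathbf e_1,\dots,\mathbf e_k$ be the standard basis. Define $\Omega:G^k\to G^k$ by
$$\Omega_l(x)=\det(\rho_1,\dots,\rho_{k-2},x,\mathbf e_l).$$
This is a signed sum of terms $x_i\prod_{j\ne i,l}v_j$ with $i\ne l$, where $v_j$ is the $j$-th coordinate of one of the $\rho$'s. So $\Omega(\mathbf K)\prec\mathbf U$ by \eqref{mono}.

For $x\in\mathbf K$, the $k$ vectors $\rho_1,\dots,\rho_{k-2},x,\mathbf e_l-\lambda_l\mathbf e_k$ lie in the kernel of $\lambda$ modulo $q'$. This kernel has $k-1$ generators, so their determinant vanishes modulo $q'$. That is,
$$\Omega(x)\equiv\Omega_k(x)\lambda\pmod{q'}.$$
As $q/q'\la1$, the vectors $\Omega_k(x)\lambda$ with $x\in\mathbf K$ lie in $\la1$ translates of $\mathbf U$. By \eqref{line}, $\Omega_k$ takes $\la1$ values on $\mathbf K$. There are boundedly many tuples $(\rho_1,\dots,\rho_{k-2})$, so all the corresponding forms $\Omega_k$ are constant on some $\mathbf K'\subset\mathbf K$ with $|\mathbf K'|\ga q^\kappa$.

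Let a bar denote deletion of the last coordinate and reduction modulo $q'$. It identifies the kernel of $\lambda$ modulo $q'$ with $(\Z/q'\Z)^{k-1}$, in which $\bar L$ has index $I\la q^{C_1\eps}$. For $y\in\mathbf K'-\mathbf K'$ we have $\det(\bar\rho_1,\dots,\bar\rho_{k-2},\bar y)=0$ for all $\rho_j\in\mathcal R$. By multilinearity the same holds for all $\bar\rho_j\in\bar L$. Since $\bar L$ contains $I$ times each basis vector, $I^{k-2}\bar y=0$. Therefore
$$q^\kappa\la|\mathbf K'|\le(I^{k-2}q/q')^{k-1}\la q^{k^2C_1\eps},$$
which is false if $\eps$ is small enough.
\end{proof}

\section{\bf Sum-product sets in the integers}\label{global}

We now prove Theorem~\ref{main}. As $1\in A_i$, we may discard the sets of dimension zero. Fix $0<\sigma_i<\dim A_i$ with $\sum\sigma_i>1$, and note that $k\ge2$. For large $X$, let $\mu_{i,X}$ be a measure on $A_i$ which is $(\sigma_i,C)$-spread at scale $X$. Put
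$$B=A_1\cdots A_k,\qquad B'=A_1\cdots A_{k-1}.$$
Implied constants may depend on the $A_i$ and on all fixed parameters. Fourier transforms are now taken on $\R$, with $\widehat\eta(\xi)=\int e(\xi x)\,d\eta(x)$. We use three known results.

\begin{thm}[Orponen, de Saxc\'e and Shmerkin {\cite[Theorem 1.5]{OSS}}]\label{real}
Let $s_1,\dots,s_k\in(0,1]$ have sum greater than $1$, and let $C\ge1$. There is $\tau>0$ with the following property. If $R\ge1$ and $y_1,\dots,y_k\in[-1,1]$ are independent random variables with $\PP(y_i\in I)\le C|I|^{s_i}$ for all intervals $I$ of length $|I|\ge1/R$, then $|\E\,e(Ry_1\cdots y_k)|\ll R^{-\tau}$.
\end{thm}

The hypothesis in \cite{OSS} is an energy bound at scale $1/R$, which follows from ours on decreasing the $s_i$ slightly. If $x$ has law $\mu_{i,X}$, then $x/X$ satisfies our hypothesis with $s_i=\sigma_i$ for every $R\le X$.

\begin{lemma}[Double large sieve {\cite[Lemma 2.4]{BI}}]\label{dls}
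Let $\mathbf x,\mathbf y\in\R^2$ be independent, finitely supported random vectors with $|x_i|\le X_i$ and $|y_i|\le Y_i$. Let $\mathbf x',\mathbf y'$ be independent copies. Then
$$
|\E\,e(\mathbf x\cdot\mathbf y)|^2\ll\prod_{i=1}^2(1+X_iY_i)\ \PP\Big(|x_i-x_i'|\le\tfrac1{2Y_i}\ \forall i\Big)\,\PP\Big(|y_i-y_i'|\le\tfrac1{2X_i}\ \forall i\Big).
$$
\end{lemma}

\begin{thm}[S\'ark\"ozy \cite{Sa}]\label{sark}
Let $\alpha>0$, let $L$ be a large integer, and let $S\subset\Z\cap[0,L]$ satisfy $|S|\ge\alpha L$. Then, for some $h\ll_\alpha1$, the set $hS$ contains a progression with $L$ terms and difference $\ll_\alpha1$.
\end{thm}

The next two lemmas deal with residue classes and with short intervals.

\begin{lemma}\label{classes}
There is $h$ such that, for large $X$ and every $d\le X$, the set $hB\cap[0,hX^k]$ meets every class modulo $d$.
\end{lemma}

\begin{proof}
Let $z=x_0+x_1\cdots x_k\in2B$, where the variables are independent, $x_0$ is uniform on $\{0,1\}$, and $x_i$ has law $\mu_{i,X}$. A class modulo $r\le X$ has $\mu_{i,X}$-measure at most $2Cr^{-\sigma_i}$. So there is $\tau>0$ such that $|\E\,e(az/r)|\le r^{-\tau}$ whenever $2\le r\le X$ and $(a,r)=1$. For large $r$ this is Proposition~\ref{modq} applied to $ax_1,x_2,\dots,x_k$, and for bounded $r$ it comes from $x_0$. Now add $\lceil3/\tau\rceil$ independent copies of $z$. The absolute values of the nontrivial Fourier coefficients of this sum modulo $d$ add up to at most $\sum_{r\ge2}r^{-2}<1$. Hence every class has positive probability.
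\end{proof}

\begin{lemma}\label{gaps}
For every $\eps>0$ there is $h$ such that $hB$ meets $[Y-Y^\eps,Y]$ for all large $Y$.
\end{lemma}

\begin{proof}
Let $\eta$ be the law of $x_1\cdots x_k/X^k$, with $x_i$ as above. Theorem~\ref{real} gives $\widehat\eta(\xi)\ll(1+|\xi|)^{-\tau}$ for $|\xi|\le X$. Let $h_0=\lceil3/\tau\rceil$, and let $\phi$ be a fixed smooth probability density on $[0,1]$, rescaled to $[0,X^{-1/2}]$. The probability density $g=\eta^{*h_0}*\phi$ is supported on $[0,h_0+1]$, and $\widehat g(\xi)\ll(1+|\xi|)^{-3}$ for all $\xi$. So $g'\ll1$, and $g>0$ on some interval $[u,u+c]$, with $c>0$ independent of $X$.

Put $C_0=(h_0+1)^2/c$ and $m=\lceil C_0/(u+c)\rceil\ll1$. Then $C_0/m\in[u,u+c]$, so some $b\in h_0B$ satisfies $0\le C_0/m-b/X^k\le X^{-1/2}$. Choosing $X$ with $C_0X^k=Y$, we get
$$0\le Y-mb\ll Y^{1-1/(2k)}.$$
Repeat this with $Y-mb$ in place of $Y$. After boundedly many steps the remainder is at most $Y^\eps$.
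\end{proof}

It remains to find a long progression. We first build a large set out of $k-1$ factors. The last factor will then provide the coefficients of a linear form.

\begin{lemma}\label{size}
Let $0<\omega<\min(1,\sigma_1+\dots+\sigma_{k-1})$. There is $h$ such that $|hB'\cap[0,N]|\ge N^\omega$ for all large $N$.
\end{lemma}

\begin{proof}
Fix $\omega<\omega_1<\omega_2<\min(1,\sigma_1+\dots+\sigma_{k-1})$. Let $R$ be large and $Y\ge R$. Let $\eta$ be the law of $x_1\cdots x_{k-1}/(YR^{k-2})$, where $x_1$ has law $\mu_{1,Y}$ and the other $x_i$ have laws $\mu_{i,R}$. We claim that, for a small fixed $\kappa>0$, the set
$$\{\xi\in[-R/2,R/2]:\ |\widehat\eta(\xi)|\ge R^{-\kappa}\}$$
has Lebesgue measure at most $R^{1-\omega_1}$.

If not, it has a subset $\Xi$ of measure at least $R^{1-\omega_1}/4$ on which $\widehat\eta$ stays in one quadrant. Put $s=1-\omega_2$, and let the interval $I\subset[-R/2,R/2]$ maximize $|\Xi\cap I|/|I|^s$. Then $|I|^{\omega_2}\ge R^{\omega_2-\omega_1}/4$. Let $\xi,\xi'$ be independent and uniform on $\Xi\cap I$. By maximality, $(\xi-\xi')/|I|$ satisfies the hypothesis of Theorem~\ref{real} with exponent $s$. That theorem, with $|I|$ in place of $R$, and the Cauchy--Schwarz inequality give
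$$
\tfrac12R^{-2\kappa}\le|\E\,\widehat\eta(\xi)|^2\le\E\,\widehat\eta(\xi-\xi')\ll|I|^{-\tau}.
$$
This is false for small $\kappa$, which proves the claim.

For $h_0=\lceil1/\kappa\rceil$ we get $\int_{-R/2}^{R/2}|\widehat\eta|^{2h_0}\ll R^{1-\omega_1}$. By comparison with Fej\'er's kernel, two independent samples of $\eta^{*h_0}$ are within $1/R$ of each other with probability $\ll R^{-\omega_1}$. So the support of $\eta^{*h_0}$ contains $\gg R^{\omega_1}$ points with mutual distances greater than $2h_0/R$.

Taking $Y=R^j$, we obtain a set $W_j\subset h_0B'\cap[0,h_0R^{j+k-2}]$ with $\gg R^{\omega_1}$ elements and with gaps greater than $2h_0R^{j+k-3}$. The sum $W_1+\dots+W_J$ is therefore direct. It has $\gg R^{J\omega_1}$ elements, all at most $2h_0R^{J+k-2}$. Choose $J$ with $J\omega_1>(J+k-2)\omega$, and then $R$ with $2h_0R^{J+k-2}=N$.
\end{proof}

\begin{lemma}\label{form}
Fix $\omega\in(1-\sigma_k,1)$ and $J\in\N$. There is $m$ with the following property. If $M$ is large and $W$ carries a measure $\nu$ which is $(\omega,1)$-spread at scale $M$, then there are $v_1,\dots,v_m\in A_k\cap[0,M^J]$ such that
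$$|v_1\cdot W+\dots+v_m\cdot W|\gg M^{J+1}.$$
\end{lemma}

\begin{proof}
For $Y\ge M$, let $v$ and $u$ be independent with laws $\mu_{k,Y}$ and $\nu^\circ$, and put
$$F_Y(\theta)=\E|\widehat\nu(\theta v)|^2=\E\,e(\theta vu)\in[0,1].$$
Write $\theta=a/r+\beta$ with $(a,r)=1$, $r\le M$ and $|\beta|\le1/(rM)$. Put $Z=1+|\beta|YM$ and $c=(\omega+\sigma_k-1)/2$. We claim that
\begin{equation}\label{bil}
F_Y(\theta)\ll(rZ)^{-c}\qquad\text{if }rZ\le2M.
\end{equation}
Apply Lemma~\ref{dls} to $\mathbf x=(\{av/r\},v/Y)$ and $\mathbf y=(u\bmod r,\beta Yu)$, with $X_1=X_2=1$, $Y_1=r$ and $Y_2=Z$. The first event there forces $v\equiv v'\pmod r$ and $|v-v'|\le Y/Z$. Given $v'$, this confines $v$ to a progression with $\ll Y/(rZ)$ terms. Likewise the second event confines $u$ to a progression with $\ll M/(rZ)$ terms. Hence $F_Y(\theta)^2\ll(rZ)^{1-\sigma_k-\omega}$, which is \eqref{bil}.

Let $F$ be the product of the $F_Y$ over $Y=M^{j/2}$, $2\le j\le2J$, and let $D_j$ be the corresponding values of $rZ$. Then $D_2\le2M$ and $D_{j+1}\le M^{1/2}D_j$. If $D_{2J}\le2M$, then $F(\theta)\ll D_{2J}^{-c}$. Otherwise some $D_j$ lies in $[M^{1/2},2M]$, and $F(\theta)\ll M^{-c/2}$. For an integer $l\ge(2J+2)/c$ we deduce
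$$
\int_0^1F(\theta)^l\,d\theta\ll M^{-J-1}+\sum_{r\ge1}r^{-3}\int_\R\frac{d\beta}{(1+|\beta|M^{J+1})^4}\ll M^{-J-1}.
$$
Now $F(\theta)^l$ is an average of products $\prod_{i\le m}|\widehat\nu(\theta v_i)|^2$, with $m=(2J-1)l$ and $v_i\in A_k\cap[0,M^J]$. So one such product has integral $\ll M^{-J-1}$. This integral is the squared $\ell^2$-norm of a probability measure on $v_1\cdot W+\dots+v_m\cdot W$, and the lemma follows by Cauchy--Schwarz.
\end{proof}

\begin{prop}\label{longap}
There are $h$ and $K>3k$ such that, for all large $N$, the set $hB\cap[0,N^K]$ contains a progression $\{a+dj:0\le j\le N^{3k}\}$ with $1\le d\le N^2$.
\end{prop}

\begin{proof}
Fix $1-\sigma_k<\omega<\omega'<\min(1,\sigma_1+\dots+\sigma_{k-1})$. Lemma~\ref{size} gives $W_0\subset h_0B'\cap[0,N]$ with $|W_0|\ge N^{\omega'}$. Among the progressions in $[0,N]$, let $P=\{a_0+d_0w:0\le w<M\}$ maximize $|W_0\cap P|/|P|^\omega$. Then $M^{1-\omega}\gg N^{\omega'-\omega}$, so $N^{\omega'-\omega}\le M\le N+1$ and $d_0\le N$. By maximality, the uniform measure on
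$$W=\{w:\ a_0+d_0w\in W_0\cap P\}$$
is $(\omega,1)$-spread at scale $M$.

Apply Lemma~\ref{form} with $J\ge3k/(\omega'-\omega)$. The set $S=\sum v_i\cdot W$ contains a positive proportion of the integers in $[0,mM^{J+1}]$. By Theorem~\ref{sark}, a bounded sumset of $S$ contains a progression with $mM^{J+1}$ terms and bounded difference. Since
$$a_0\sum v_i+d_0\cdot S\subset\sum v_i\cdot W_0\subset mh_0B\cap[0,mM^JN],$$
the proposition holds with $K=J+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $h$ large enough for Proposition~\ref{longap}, Lemma~\ref{classes}, and Lemma~\ref{gaps} with $\eps=1/(2K)$. Let $n$ be large, put $N=(n/2)^{1/K}$, and take $a\le n/2$ and $d\le N^2$ from Proposition~\ref{longap}. Lemma~\ref{gaps}, with $Y=n-a-N^{2k+1}$, gives $b_1\in hB$ such that
$$N^{2k+1}\le n-a-b_1\le2N^{2k+1}.$$
Lemma~\ref{classes}, with $X=N^2$, gives $b_2\in hB$ with $b_2\le hN^{2k}$ and $b_2\equiv n-a-b_1\pmod d$. Then $n-b_1-b_2=a+dj$ with $0\le j\le N^{3k}$, so $n\in3hB$. The finitely many remaining integers are bounded sums of $0$'s and $1$'s.
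\end{proof}

\section{\bf Construction of large sets $A$ such that $A^k$ is not a basis}\label{example}

The construction is an arithmetic version of the lacunary sets of \cite[Example 1.13]{OSS}.

\begin{proof}[Proof of Theorem~\ref{sharp}]
For a sequence of primes $p_j$, put $L_j=\lfloor p_j^{1/k}/\log p_j\rfloor$ in case (a) and $L_j=\lfloor\log p_j\rfloor$ in case (b). Put $T_j=\exp(p_j^2)$. We choose the primes so that $1\le L_j<p_j$ and $L_{j+1}\ge T_j$. Let
$$A=\{a\in\N_0:\ (a\bmod p_j)\le L_j\text{ for every $j$ with }T_j\le a\},$$
where $a\bmod p$ is the least nonnegative residue. Clearly $0,1\in A$.

If $a\in A$ and $(a\bmod p_j)>L_j$, then $L_j<a<T_j$. This happens for at most one $j$. So every $n\in hA^k$ satisfies $(n\bmod p_j)\le hL_j^k$ for all but at most $hk$ indices $j$. For any $j_0$, the upper density of $hA^k$ is therefore at most
$$\sum_{j=j_0}^{j_0+hk}\frac{hL_j^k+1}{p_j}.$$
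This tends to $0$ as $j_0\to\infty$, for the given $k$ in case (a) and for every $k$ in case (b).

Let $X$ be large, and let $J$ be the largest index with $T_J\le X$. Then $p_1\cdots p_J\le p_J^2\le\log X$. The set $A_X$ of integers $a\in[0,X]$ with $(a\bmod p_j)\le L_j$ for all $j\le J$ lies in $A$. With $\delta_j=(L_j+1)/p_j$, we have $|A_X|\gg X\prod_{j\le J}\delta_j\ge X/\log X$.

It remains to find the dimension in case (a). Fix $\sigma<1/k$, so that $\delta_j\ge p_j^{\sigma-1}$ for all large $j$. Let $P\subset[0,X]$ be a progression of difference $d$. If $|P|\ge\log X$, then $d\le2X/|P|$, and the Chinese remainder theorem gives
$$
\frac{|A_X\cap P|}{|A_X|}\ll\frac{|P|}X\prod_{j\le J,\ p_j\mid d}\delta_j^{-1}\ll\frac{|P|}X\,d^{1-\sigma}\ll\left(\frac{|P|}X\right)^\sigma.
$$
If $|P|<\log X$, the left side is $\ll X^{-1}\log^2X\ll X^{-\sigma}$. Thus $\dim A\ge1/k$, and equality follows from Theorem~\ref{main}.
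\end{proof}

\section{\bf Multiplicative sets}\label{multi}

The condition in Theorem~\ref{mult} is necessary, since a basis of order $h$ has $(S(X)+1)^h\ge X$. Suppose from now on that $S$ is multiplicative and that $S(X)\ge X^\delta$ for large $X$.

For each prime dividing an element of $S$, take its least power greater than $1$ that lies in $S$. List these pairwise coprime numbers as $g_1<g_2<\cdots$. For $I\subset\N$, let $S_I\subset S$ be the set of products $\prod_{i\in F}g_i$ over the finite sets $F\subset I$.

\begin{lemma}\label{subclass}
If $Y$ is large and $I\subset\N$ is a residue class with modulus $K\le(\log\log Y)^3$, then $S_I(Y)\ge Y^{\delta/2}$.
\end{lemma}

\begin{proof}
The number of $n\le Y$ with a given set $\mathcal P$ of prime factors is at most $Y^\eps\prod_{p\in\mathcal P}(p^\eps-1)^{-1}\ll_\eps Y^\eps$. Replacing each prime power exactly dividing $n\in S$ by the corresponding $g_i$, we get $S_\N(Y)\ge Y^{\delta-o(1)}$.

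Cut $\N$ into blocks of $K$ consecutive integers, and let $\prod_{i\in F}g_i\le Y$. For each block meeting $F$, other than the first block of $\N$, select the element of $I$ in the preceding block. The selected indices define an element of $S_I\cap[1,Y]$. We have $|F|\le w$ for an integer $w\ll\log Y/\log\log Y$, and the selected indices confine $F$ to a set of at most $K(w+1)$ integers. So each element arises at most $(6K)^w=Y^{o(1)}$ times.
\end{proof}

\begin{prop}\label{multdim}
For every residue class $I\subset\N$ we have $\dim S_I\ge\delta/60$.
\end{prop}

\begin{proof}
Let $k$ be the modulus of $I$. Choose disjoint residue classes $I_1,I_2,\ldots\subset I$, where $I_j$ has modulus $k2^{t_j}$ with $2j^2\le2^{t_j}<4j^2$. This can be done greedily, because $\sum2^{-t_j}<1$. Put $c=\delta/10$, and let $C_0$ be a large constant. Given a large $X=X_0$, we define sets $\mathcal F_l$ and numbers $X_{l+1}$ as long as $X_l\ge C_0$.

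Let $j=\lfloor c^{-1}\log\log X_l\rfloor$. By Lemma~\ref{subclass} and the pigeonhole principle, there is $\mathcal F\subset S_{I_j}\cap[1,X_l^{1/2}]$ with $|\mathcal F|\ge X_l^{2c}$ and $\max\mathcal F\le(1+j^{-2})\min\mathcal F$. As in the usual extraction of a spread subfamily (cf.\ \cite{ALWZ}), let $d_0\in S_{I_j}$ maximize $d_0^c\,|\{s\in\mathcal F:d_0\mid s\}|$, and put
$$\mathcal F_l=\{s/d_0:\ s\in\mathcal F,\ d_0\mid s\},\qquad X_{l+1}=X_l/\max\mathcal F_l.$$
Then $|\mathcal F_l|\ge X_l^c$, and so $X_l^{1/2}\le X_{l+1}\le X_l^{1-c}$. In particular, different $l$ use different $j$.

For every $d\in\N$, the proportion of $\mathcal F_l$ divisible by $d$ is at most $d^{-c}$. Indeed, suppose that $d$ has multiples in $\mathcal F_l$, and let $d'$ be the product of the $g_i$ not coprime to $d$. Then $d'\ge d$, all these multiples are divisible by $d'$, and $d_0d'\in S_{I_j}$. The bound now follows from the choice of $d_0$.

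Choose $s_l\in\mathcal F_l$ uniformly and independently, and let $s=\prod s_l\in S_I$. Since $\prod_j(1+j^{-2})$ converges, $X\ll s\le X$. The sets $\mathcal F_l$ involve disjoint sets of primes, so any product $t$ of some of the $s_l$ satisfies $\PP(d\mid t)\le d^{-c}$.

Let $C_0^2\le R\le X$. The first $l$ with $X_l\le R$ has $X_l\ge R^{1/2}$. Hence $s_l\le R^{1/2}$ and $|\mathcal F_l|\ge R^{c/2}$. Put $t=s/s_l$, so that $t\gg X/R^{1/2}$. Given $t$, only $O(1)$ values of $s_l$ put $s$ in a prescribed interval of length $X/R$. Such an interval therefore has probability $\ll R^{-c/2}$.

If $R$ is an integer, the divisor bound gives $\PP(\gcd(t,R)>R^{1/2})\ll R^{-c/3}$. When $\gcd(t,R)\le R^{1/2}$, the value of $t$ and the class of $s$ modulo $R$ determine $s_l$. So a class modulo $R$ has probability $\ll R^{-c/3}$. Both bounds are trivial for $R<C_0^2$.

Finally, let $P\subset[0,X]$ be a progression, and put $R=(X/|P|)^{1/2}$. Either $P$ lies in an interval of length $X/R$, or its difference lies between $R$ and $X$. In both cases $\PP(s\in P)\ll(|P|/X)^{c/6}$.
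\end{proof}

\begin{proof}[Proof of Theorem~\ref{mult}]
Take $k>60/\delta$, and let $A_1,\dots,A_k$ be the sets $S_I\cup\{0\}$ as $I$ runs through the classes modulo $k$. Then $A_1\cdots A_k\subset S\cup\{0\}$, and $\sum\dim A_i>1$ by Proposition~\ref{multdim}. Theorem~\ref{main} completes the proof.
\end{proof}

\begin{rmk}
Our proofs give no explicit value of $h$, so they say nothing about the bases with two summands studied in \cite{HPP}. Any bound for $h$ must involve more than the dimension: the set $A=\{1\}\cup m\cdot\N_0$ has dimension $1$, and $hA^k=\N_0$ requires $h\ge m-1$.
\end{rmk}

\end{document}
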